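\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\EE{\mathbb E}
\def\eps{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{A 27/32 Approximation for MAX SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a randomized polynomial-time algorithm for weighted MAX SAT, with clauses of arbitrary lengths, whose approximation ratio is arbitrarily close to $27/32=0.84375$. The best ratio proved previously is $5/6$, due to Deng. The new guarantee also exceeds $0.8434$, the ratio conjectured on numerical evidence by Avidor, Berkovitch, and Zwick in 2005. The algorithm solves a semidefinite relaxation, samples one latent Gaussian vector, and sets each variable by a coin whose bias depends on the variable's relaxed value and on the sign of its latent coordinate. The analysis uses only pairwise correlations. Its numerical part consists of explicit evaluations of elementary functions, which are tabulated.
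\end{abstract}

\section{Introduction}

This paper improves the approximation ratio for MAX SAT. An instance consists of $n$ Boolean variables and a list of clauses, each a disjunction of literals with a nonnegative weight. The task is to maximize the total weight of the satisfied clauses, and the maximum is denoted by OPT. Clause lengths are not restricted. Our result is the following.

\begin{Theorem}\label{t:main}
For every fixed $\delta>0$, there is a randomized polynomial-time algorithm that, given a weighted MAX SAT instance, returns an assignment of expected weight at least $(27/32-\delta)\,{\rm OPT}$.
\end{Theorem}

The approximability of MAX SAT has been studied since Johnson \cite{J} obtained the ratio $1/2$. Network flow and linear programming methods reach $3/4$ \cite{Y,GW94}. Semidefinite programming gave $0.7584$ in \cite{GW95}, and mixtures of several rounding procedures raised this to $0.7846$ \cite{AW}, $0.7877$ \cite{A}, and $0.7968$ \cite{ABZ}. The last value stood from 2005 until the recent work of Deng \cite{D}. That work proves $0.801$ by a short argument, and $5/6$ with the aid of $150{,}992$ machine-checked certificates.

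A second line of work proposes algorithms whose ratios rest on unproved descriptions of the worst vector configuration for a clause. The conjectured values are $0.8331$ \cite{AW}, $0.8353$ \cite{A}, and $0.8434$ \cite{ABZ}. The obstacle to a proof is that a clause of length $k$ leads to a $k$-dimensional Gaussian integral, which must be bounded for all admissible correlation matrices and all $k$. No algorithm was known to attain $0.8434$; see \cite{BHPZ,D}. Theorem \ref{t:main} shows that this ratio can be exceeded. Our algorithm differs from that of \cite{ABZ}, and their conjecture on worst configurations is neither used nor proved here.

On the hardness side, it is NP-hard to improve on $7/8$ \cite{H}, a ratio that is attained when clauses have at most three literals \cite{KZ,Z}. For general clauses, Brakensiek, Huang, Potechin, and Zwick \cite{BHPZ} rule out the ratio $0.8734$, assuming the Unique Games Conjecture and ${\rm P}\ne{\rm NP}$.

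The closest work to ours is \cite{D}. We use the same spanning tree constraints, which come from the inequality of Hunter \cite{Hu} and Worsley \cite{W}. As in \cite{D}, a hyperplane step is followed by independent noise, and the conditional failure probability of a long clause is bounded by a quadratic polynomial, in the spirit of \cite{DS}. Randomized rounding of Gaussian projections is studied in \cite{FL}, and rounding according to both a variable's bias and the projection of its centered vector appears in \cite{LLZ}. Piecewise linear marginal probabilities similar to ours are used in \cite{GW94,AW}.

Three features account for the improvement. First, the marginal probabilities are produced entirely by the noise, so the latent signs have a symmetric distribution and all their odd moments vanish. Second, an induction on the clause length removes strongly correlated literals, after which the arcsine law is nearly linear. Third, a weighted inequality for pairs of literals turns the constraints of the relaxation into a variance bound that holds for all lengths and for unequal biases.

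Section \ref{s:alg} describes the algorithm and reduces Theorem \ref{t:main} to a statement about one clause. Section \ref{s:short} treats clauses with at most three literals, and Section \ref{s:long} treats all others. Section \ref{s:concl} gives closing comments. Appendices \ref{a:prob}, \ref{a:pair}, and \ref{a:single} prove the lemmas.

\section{The algorithm}\label{s:alg}

We may assume that each clause is nonempty and involves distinct variables, since repeated literals can be merged and tautologies set aside.

\subsection{The relaxation}

The relaxation has unit vectors $e_0,e_1,\ldots,e_n$. The $i$th variable is represented by $e_i$ and its negation by $-e_i$. We impose the triangle inequalities
\begin{equation}\label{e:tri}
e\cdot e'+e\cdot e''+e'\cdot e''\ge -1,\qquad e,e',e''\in\{\pm e_0,\ldots,\pm e_n\}.
\end{equation}
Consider a clause $C$ whose $k$ literals have vectors $f_1,\ldots,f_k$, and set
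\[
y_i=\frac{1+e_0\cdot f_i}{2},\qquad y_{ij}=\frac{(e_0+f_i)\cdot(e_0+f_j)}{4},\qquad Y=\sum_{i=1}^k y_i .
\]
One thinks of $y_i$ as the probability that literal $i$ is true, and of $y_{ij}$ as the probability that literals $i$ and $j$ are both true. For distinct $i,j,l$, (\ref{e:tri}) gives
\begin{gather}
\max(0,y_i+y_j-1)\le y_{ij}\le\min(y_i,y_j),\label{e:frechet}\\
y_{ij}+y_{il}-y_{jl}\le y_i,\qquad y_i+y_j+y_l-y_{ij}-y_{il}-y_{jl}\le 1.\label{e:tri2}
\end{gather}
The relaxed value of the clause is
\begin{equation}\label{e:z}
z(C)=\min\Big\{1,\ Y-\max_{\cal T}\sum_{\{i,j\}\in{\cal T}}y_{ij}\Big\},
\end{equation}
where ${\cal T}$ ranges over the spanning trees on $\{1,\ldots,k\}$. By (\ref{e:frechet}), $0\le z(C)\le Y$. The relaxation maximizes the weighted sum of the $z(C)$ subject to (\ref{e:tri}).

An assignment is encoded by taking $e_i=\pm e_0$. Then $Y-\sum_{\cal T}y_{ij}$ counts the components that the true literals induce in ${\cal T}$, so $z(C)$ is the indicator that $C$ is satisfied. The optimum of the relaxation is therefore at least OPT. The objective is concave in the Gram matrix of the vectors and is evaluated by maximum spanning tree computations. Hence the ellipsoid method solves the relaxation to any fixed relative accuracy in polynomial time \cite{GLS}.

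\subsection{Rounding}

Throughout the paper,
\[
a=\frac{27}{32},\qquad \eps=1-a=\frac{5}{32}=0.15625,\qquad \kappa^2=\frac{7}{15},\quad\kappa>0 .
\]
For $y\in[0,1]$, write $q=1-y$, $s=\sqrt{yq}$, $\sigma=\kappa s$, and
\begin{equation}\label{e:m}
m(y)=\begin{cases}
a(1-y), & 0\le y\le 0.2,\\
\frac{19}{24}-\frac{7}{12}y, & 0.2\le y\le 0.8,\\
1-ay, & 0.8\le y\le 1.
\end{cases}
\end{equation}
The three closed intervals in (\ref{e:m}) are called {\it pieces}. The function $m$ is continuous and $m(1-y)=1-m(y)$. Put $p^{\pm}=m\pm\sigma$. A subscript $i$ on any function of $y$ denotes its value at $y_i$. The following lemma is proved in Appendix \ref{a:prob}.

\begin{Lemma}\label{l:basic}
For all $y\in[0,1]$,
\[
aq\le m\le\min(1-ay,\ ae^{-y}),\qquad 0\le p^-\le p^+\le 1-0.3s^2 .
\]
\end{Lemma}

The rounding has two steps.
\begin{itemize}
\item[1:] Draw a standard Gaussian vector $g$. For a variable with vector $e$ and $y=(1+e_0\cdot e)/2$, let $\xi\in\{-1,1\}$ be the sign of the standard normal variable
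\[
Z=\frac{g\cdot(e-(e\cdot e_0)e_0)}{2s}.
\]
If $s=0$, let $Z$ be an independent standard normal variable instead.
\item[2:] Given the signs, and independently for different variables, make the variable false with probability $m-\sigma\xi$.
\end{itemize}
Negation replaces $(y,\xi)$ by $(1-y,-\xi)$, so the same rule describes negated literals. Thus the probability that $C$ is not satisfied is
\begin{equation}\label{e:P}
P(C)=\EE\Big[\prod_{i=1}^k p_i\Big],\qquad p_i=m_i-\sigma_i\xi_i .
\end{equation}

\begin{Proposition}\label{p:clause}
For every feasible solution of the relaxation and every clause $C$,
\[
P(C)\le\eps+au,\qquad\mbox{where } u=1-z(C).
\]
Equivalently, $C$ is satisfied with probability at least $a\,z(C)$.
\end{Proposition}

Theorem \ref{t:main} follows by summing over the clauses. As in \cite{GW95}, the loss $\delta$ accounts for solving the relaxation and sampling with finite precision. Sections \ref{s:short} and \ref{s:long} prove Proposition \ref{p:clause}, writing $P$ for $P(C)$.

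\subsection{Correlations of the signs}

Let $\rho_{ij}$ be the correlation of the latent variables $Z_i$ and $Z_j$. Then
\[
s_is_j\rho_{ij}=c_{ij}:=y_{ij}-y_iy_j .
\]
The vector $(\xi_1,\ldots,\xi_k)$ has the same law as its negative. By the classical arcsine law (see \cite{GW95}),
\[
\EE[\xi_i\xi_j]=r(\rho_{ij}),\qquad r(\rho)=\frac{2}{\pi}\arcsin\rho .
\]
We use three upper bounds on $r$:
\begin{align}
r(\rho)&\le\max(\rho,\,2\rho/\pi), && -1\le\rho\le1,\label{e:r1}\\
r(\rho)&\le 0.53+1.38\rho, && -1\le\rho\le1,\label{e:r2}\\
r(\rho)&\le 0.0425+0.75\rho, && -1\le\rho\le 29/32.\label{e:r3}
\end{align}
The first holds because $r$ is concave on $[-1,0]$ and convex on $[0,1]$. For $\lambda>2/\pi$, the maximum of $r(\rho)-\lambda\rho$ on $[-1,0]$ occurs at $\rho=-\sqrt{1-4/(\pi\lambda)^2}$. It is $0.5296\ldots$ for $\lambda=1.38$ and $0.0418\ldots$ for $\lambda=0.75$. For $\rho\ge0$, convexity reduces (\ref{e:r2}) and (\ref{e:r3}) to the endpoints, and $r(29/32)-0.75\cdot 29/32=0.0424\ldots$.

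\section{Short clauses}\label{s:short}

\subsection{One and two literals}

When $k=1$, Lemma \ref{l:basic} gives $P=m_1\le1-ay_1=\eps+au$.

When $k=2$, we have $u=1-y_1-y_2+y_{12}\ge(1-y_1-y_2)_+$ and $c_{12}=u-q_1q_2$. Since $4\cdot0.299\cdot0.235>0.53^2$, we also have $0.53s_1s_2\le0.299q_1q_2+0.235y_1y_2$. By (\ref{e:r2}),
\[
P=m_1m_2+\kappa^2s_1s_2\,r(\rho_{12})\le m_1m_2+\kappa^2(1.38u-1.081q_1q_2+0.235y_1y_2).
\]
As $a-1.38\kappa^2=0.19975$, it follows that $P-au\le F(y_1,y_2)$, where
\[
F(y_1,y_2)=m_1m_2-\kappa^2(1.081q_1q_2-0.235y_1y_2)-0.19975(1-y_1-y_2)_+ .
\]
This function is piecewise affine in each variable separately. Its maximum is therefore attained on the line $y_1+y_2=1$ or on the grid $\{0,0.2,0.8,1\}^2$.

On the line, $F=m(1-m)-0.3948\,y(1-y)$, which is symmetric about $y=1/2$. Its derivative is at least $0.185-0.635y>0$ on $[0,0.2]$, and equals $(49/144-0.3948)(1-2y)\le0$ on $[0.2,0.5]$. The maximum on the line is thus at a grid point. Table \ref{t:two} shows that $F\le\eps$ on the grid, which proves Proposition \ref{p:clause} for $k=2$.

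\begin{table}[h]
\centering
\begin{tabular}{|c|cccc|}
\hline
$y_1\backslash y_2$ & 0 & 0.2 & 0.8 & 1\\
\hline
0 & 0.008 & 0.007 & 0.134 & 0.132\\
0.2 & & 0.018 & 0.15621 & 0.128\\
0.8 & & & 0.15564 & 0.139\\
1 & & & & 0.135\\
\hline
\end{tabular}
\caption{\label{t:two}\textit{Values of the symmetric function $F$, rounded up.}}
\end{table}

\subsection{Three literals}

The induction in Section \ref{s:long} requires a smaller coefficient of $u$ than Proposition \ref{p:clause} does.

\begin{Proposition}\label{p:three}
If $k=3$, then $P\le\eps+u/2$.
\end{Proposition}

\noindent{\bf Proof of Proposition \ref{p:three}:}
Here $\{i,j,l\}$ always denotes $\{1,2,3\}$. Let
\[
t=\min(y_{12},\ y_{13},\ y_{23},\ 1-Y+y_{12}+y_{13}+y_{23}).
\]
Give the set $\{1,2,3\}$ mass $t$, each $\{i,j\}$ mass $y_{ij}-t$, each $\{i\}$ mass $y_i-y_{ij}-y_{il}+t$, and $\emptyset$ mass $1-Y+y_{12}+y_{13}+y_{23}-t$. These masses sum to one, and they are nonnegative by (\ref{e:frechet}) and (\ref{e:tri2}). The resulting random set has inclusion probabilities $y_i$ and $y_{ij}$, and by (\ref{e:z}) it is empty with probability $u$.

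Put $\alpha=0.297<2\kappa^2/\pi$ and $\psi(c)=\max(\kappa^2c,\alpha c)$. Odd moments of the signs vanish, so (\ref{e:P}) and (\ref{e:r1}) give
\[
P-\frac u2\le F:=m_1m_2m_3+m_1\psi(c_{23})+m_2\psi(c_{13})+m_3\psi(c_{12})-\frac u2 .
\]
We regard $F$ as a function of an arbitrary distribution on the subsets of $\{1,2,3\}$, and show that $F\le\eps$. Mass will be moved at unit rate in ways that do not decrease $F$. Along each move $F$ is Lipschitz, and $F'$ denotes its derivative, which exists almost everywhere. We use $|m'|\ge7/12$, $\alpha\le\psi'\le\kappa^2$, and the following consequences of $q\le m/a$:
\begin{equation}\label{e:three-basic}
\kappa^2q_i\le\tfrac{7}{12}m_i,\qquad M_{ij}:=m_im_j+\psi(c_{ij})\ge m_im_j-\alpha\min(y_iy_j,q_iq_j)>0 .
\end{equation}

\smallskip\noindent{\it Step 1: sets of size two.}
Move mass from $\{1,2\}$ to $\{2\}$. Then $y_1'=-1$, $c_{12}'=-q_2$, and $c_{13}'=y_3$, so
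\[
F'\ge\tfrac7{12}M_{23}-\kappa^2q_2m_3+\alpha m_2y_3 .
\]
If $y_2\le2/3$, then $m_2\ge\frac7{12}y_2$, and $F'\ge0$ by (\ref{e:three-basic}). If $y_2\ge2/3$, then $q_2\le\frac56m_2$, and
\[
F'\ge m_2m_3\Big[\frac7{12}\Big(1-\frac{5\alpha}{6a}\Big)-\frac56\kappa^2\Big]>0 .
\]
By symmetry, all sets of size two can be emptied in this way. From now on $t$ denotes the current mass of $\{1,2,3\}$, so that $y_{ij}=t$ for every pair and $u=1-Y+2t$.

\smallskip\noindent{\it Step 2: the empty set.}
Since $m(y)\le a-\frac7{12}y$,
\begin{equation}\label{e:summ}
\kappa^2(m_1+m_2+m_3)-1\le\tfrac{29}{160}-\tfrac{49}{180}Y .
\end{equation}
Suppose that $Y\le2/3$. We have $\psi(c_{ij})\le\kappa^2t$ and $t\le Y/3$, and $Y/3$ times the right side of (\ref{e:summ}) never exceeds $0.0101$. With Lemma \ref{l:basic},
\begin{equation}\label{e:smallY}
F\le a^3e^{-Y}-\frac{1-Y}{2}+0.0101\le0.152 ,
\end{equation}
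where the convex middle expression was evaluated at $Y=0$ and $Y=2/3$.

Suppose that $Y>2/3$. Then (\ref{e:summ}) is negative, so $F$ increases when $t$ is lowered with $y_1,y_2,y_3$ fixed. This can be continued until $t=0$ or $u=0$.

\smallskip\noindent{\it Step 3: the case $u=0<t$.}
Order the literals so that $y_1\ge y_2\ge y_3$, and move mass from $\{1,2,3\}$ to $\{1\}$. The order is preserved. Put $d=1-y_2-y_3=y_1-2t$ and $\gamma_i=|m'(y_i)|$. Then $c_{12}\le c_{13}$, $c_{12}+c_{13}=-q_1d$, and
\[
F'=\gamma_2M_{13}+\gamma_3M_{12}-q_1\big[m_3\psi'(c_{12})+m_2\psi'(c_{13})\big]-m_1d\,\psi'(c_{23}).
\]
If $d\le0$, then $\psi(c_{12})+\psi(c_{13})\ge0$, and $F'\ge(m_2+m_3)(\frac7{12}m_1-\kappa^2q_1)\ge0$.

Now let $d>0$, so that $c_{12}\le0$. From $2y_2\le1+t$ and $y_2<1-t$ we get $y_2<2/3$. Hence $m_i\ge\frac{19}{24}-\frac7{12}y_i$ for $i=2,3$, and $m_2+m_3\ge1+\frac7{12}d$. Put $\nu=q_1/m_1\le1/a$. Since $y_1\ge1/3$,
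\begin{equation}\label{e:nu}
\nu(1+1.5y_1)\le1.76 .
\end{equation}
Indeed, on the middle piece this is a quadratic inequality with negative discriminant, and on the last piece $\nu\le8/13$.

If $c_{13}\le0$, replace both $\gamma_i$ by $7/12$ to get
\[
\frac{F'}{m_1}\ge\Big(1+\frac{7d}{12}\Big)\Big(\frac7{12}-\alpha\nu\Big)-d\Big(\kappa^2+\frac{7\alpha\nu}{12}\Big)
\ge\frac7{12}-0.127d-0.523\,\frac{1+7d/6}{1+1.5d},
\]
using (\ref{e:nu}) and $d\le y_1$. The last expression is concave and is positive at $d=0$ and $d=1$.

If $c_{13}>0$, replace $\gamma_2$ by $7/12$ and use $\frac7{12}\kappa^2\ge\gamma_3\alpha$ to get
\begin{equation}\label{e:pos}
\frac{F'}{m_1}\ge\Big(\frac7{12}-\alpha\nu\Big)m_3+(\gamma_3-\kappa^2\nu)m_2-d(\kappa^2+\gamma_3\alpha\nu).
\end{equation}
When $y_3<0.2$, we have $\gamma_3=a$, $m_3=a(1-y_3)$, and $m_2\ge\frac5{24}+\frac7{12}(d+y_3)$. The right side of (\ref{e:pos}) is then at least
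\[
0.667-\nu(0.348+0.022y_3+0.523d)\ge0.667-0.353\,\nu(1+1.5d)>0 .
\]
When $y_3>0.2$, we have $\gamma_3=7/12$. Also $2y_1+y_3-1\ge2t>2y_1y_3$, which forces $y_1>1/2$ and $t>0.1$. Thus $y_1\ge d+0.2$, while $d\le1-2y_3\le0.6$. Since $m_3\ge m_2$, the coefficients of $m_2$ and $m_3$ in (\ref{e:pos}) may be replaced by their average. With (\ref{e:nu}), this gives
\[
\frac{F'}{m_1}\ge\frac7{12}-0.127d-1.76\,\frac{0.382+0.396d}{1.3+1.5d}.
\]
This expression is concave and is positive at $d=0$ and $d=0.6$. Hence $F'\ge0$ in every case, and the move can be continued until $t=0$.

\smallskip\noindent{\it Step 4: the case $t=0$.}
Now $Y\le1$ and
\[
F=m_1m_2m_3-\alpha(m_1y_2y_3+m_2y_1y_3+m_3y_1y_2)-\frac{1-Y}2 .
\]
This is affine in each $y_i$ on each piece, so it suffices to treat $Y=1$ and the points with all $y_i\in\{0,0.2,0.8\}$. Such points with $Y<1$ are covered by (\ref{e:smallY}), except for $(0.8,0,0)$ and its permutations, where $F<0.132$.

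Take a maximizer on $Y=1$. If $y_i$ and $y_j$ lie in a common piece, of slope $-\gamma$, and their sum is held fixed, then $F$ is affine in $y_iy_j$ with coefficient $m_l(\gamma^2-\alpha)+2\alpha\gamma y_l>0$. Thus coordinates in a common piece are equal. Some two coordinates share a piece, because $Y=1$. Up to order, the maximizer is $(1-2y,y,y)$, and
\[
F=m(1-2y)\big[m(y)^2-\alpha y^2\big]-2\alpha y(1-2y)\,m(y).
\]
If $0.2\le y\le0.4$, all three coordinates share a piece, so $y=1/3$ and $F<0.154$. On the remaining intervals, expanding the cubic gives
\begin{align*}
F&\le0.1113+0.478y-0.834y^2\le0.151, && 0\le y\le0.1,\\
F&\le0.1484+0.033y\le0.155, && 0.1\le y\le0.2,\\
F&\le0.5874y-0.2715y^2-0.6199y^3\le0.154, && 0.4\le y\le0.5 .
\end{align*}
All of these bounds are below $\eps$. \quad$\Box$

\section{Long clauses}\label{s:long}

Define
\[
H(u)=\frac{(1+u)(5+11u)}{32}=\eps+\frac u2+\frac{11}{32}u^2 .
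\]
Since $H(u)\le\eps+au$ on $[0,1]$, the next result completes the proof of Proposition \ref{p:clause}.

\begin{Proposition}\label{p:long}
If $k\ge3$, then $P\le H(u)$.
\end{Proposition}

The proof is by induction on $k$ and occupies this section. Proposition \ref{p:three} is the base case, so let $k\ge4$.

\subsection{Reductions}

The first lemma, proved in Appendix \ref{a:prob}, handles clauses that have a small relaxed value or a nearly true literal.

\begin{Lemma}\label{l:easy}
If $k\ge4$, then $P\le a^4$. If in addition $y_i\ge0.88$ for some $i$, then $P\le\eps$.
\end{Lemma}

Since $a^4<0.507<H(0.52)$, we may assume that $u\le0.52$ and that all $y_i\le0.88$.

Suppose next that some $i\ne j$ satisfy
\begin{equation}\label{e:drop}
y_i-y_{ij}\le\tfrac3{32}s_i^2 .
\end{equation}
Let $C'$ be $C$ with literal $i$ deleted. Any spanning tree for $C'$ extends to one for $C$ by attaching $i$ to $j$, so $1-z(C')\le u+\frac3{32}s_i^2$. The function $H$ is increasing on $[0,\infty)$, with $(\log H)'\le16/5$. Lemma \ref{l:basic} and the induction hypothesis give
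\[
P(C)\le p_i^+P(C')\le e^{-0.3s_i^2}\,H\big(u+\tfrac3{32}s_i^2\big)\le H(u).
\]

We may therefore assume that (\ref{e:drop}) fails for all $i\ne j$. In particular, every $y_i$ is positive. If $y_i\le y_j$, then
\[
c_{ij}=y_iq_j-(y_i-y_{ij})\le y_iq_j-\tfrac3{32}y_iq_i\le\tfrac{29}{32}y_iq_j\le\tfrac{29}{32}s_is_j .
\]
It remains to treat clauses for which
\begin{equation}\label{e:reduced}
u\le0.52,\qquad 0<y_i\le0.88,\qquad \rho_{ij}\le 29/32\quad(i\ne j).
\end{equation}

\subsection{A second moment bound}

For $y\in[0,0.88]$, define
\begin{equation}\label{e:weights}
v=\sqrt{\frac yq},\qquad
w=\begin{cases} v, & y\le1/2,\\ (1+6y)/4, & y\ge1/2,\end{cases}
\qquad X=\max(3,\ 2.12+1.5v).
\end{equation}
The weight $w$ is chosen so that $\frac53w$ is close to $\log(p^+/p^-)$. The products $X_jw_j$ will multiply the constraints of the relaxation. They satisfy the following inequality, proved in Appendix \ref{a:pair}.

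\begin{Lemma}\label{l:pair}
If $y_i,y_j\in(0,0.88]$ and (\ref{e:frechet}) holds, then
\[
X_jw_j(y_i-y_{ij})+X_iw_i(y_j-y_{ij})\le2w_iw_j(1-\rho_{ij}).
\]
\end{Lemma}

Taking the star centered at $j$ in (\ref{e:z}) shows that $\sum_{i:\,i\ne j}(y_i-y_{ij})\ge q_j-u$. Summing Lemma \ref{l:pair} over unordered pairs therefore gives
\begin{equation}\label{e:spread}
\sum_{i\ne j}w_iw_j(1-\rho_{ij})\ge\sum_jX_jw_j(q_j-u),
\end{equation}
where the left sum is over ordered pairs. Put $A=0.7925$ and
\begin{equation}\label{e:phibeta}
\varphi=\min\big(-\log p^+,\ -\log p^--\tfrac53w\big),\qquad \beta=0.75Xwq-(1-A)w^2 ,
\end{equation}
and define the totals
\[
U=\sum_i\varphi_i,\qquad B=\sum_i\beta_i,\qquad\Omega=\sum_iw_i,\qquad T=\tfrac56\Omega,\qquad S=\sum_iw_i\xi_i .
\]
By (\ref{e:r3}) and (\ref{e:reduced}), $r(\rho_{ij})\le A-0.75(1-\rho_{ij})$ for $i\ne j$. Together with (\ref{e:spread}), this yields
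\begin{equation}\label{e:var}
\EE[S^2]\le A\Omega^2-B+0.75\,u\sum_jX_jw_j .
\end{equation}

The definition of $\varphi$ gives $p_i\le\exp(-\varphi_i-\frac56w_i(1+\xi_i))$ for both values of $\xi_i$. The variable $S$ is symmetric, $|S|\le\Omega$, and $(\cosh x-1)/x^2$ increases with $|x|$. Hence
\begin{equation}\label{e:cosh}
P\le e^{-U-T}\,\EE\big[\cosh(\tfrac56S)\big]\le e^{-U}\big(e^{-T}+G\,\EE[S^2]\big),\qquad G=\frac{(1-e^{-T})^2}{2\Omega^2}.
\end{equation}

\subsection{Completing the induction}

No pairwise quantities are left in the right side of (\ref{e:var}). The required inequalities for a single literal are collected next and proved in Appendix \ref{a:single}.

\begin{Lemma}\label{l:single}
For $y\in[0,0.88]$, one has $\varphi\ge0.03$, $\beta\ge0$, $X\le4.9(\varphi+0.6)$, and
\begin{align}
\varphi&\ge0.084w,\label{e:L0}\\
\varphi+0.05\beta&\ge0.177w,\\
\varphi+0.15\beta&\ge0.332w,\\
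\varphi+0.30\beta&\ge0.083+0.423w,\label{e:L3}\\
\varphi+0.32\beta-0.7y&\ge0.1565-0.0035w.\label{e:L4}
\end{align}
\end{Lemma}

Since $\varphi+0.6\le e^{\varphi-0.4}$ and $k\ge4$, the lemma gives $X_je^{-U}\le4.9e^{-0.49}<3.01$ for each $j$. The maximum of $(1-e^{-T})^2/T$ is $0.407\ldots$, attained where $e^T=1+2T$, so $G\Omega\le\frac5{12}\cdot0.41$. Thus $0.75e^{-U}G\sum_jX_jw_j\le0.39$, and (\ref{e:var}) and (\ref{e:cosh}) imply
\[
P\le e^{-U}\big(e^{-T}+G(A\Omega^2-B)\big)+0.39u .
\]
Set $V=U+0.7u$. We claim that
\begin{equation}\label{e:goal}
e^{-T}+GA\Omega^2\le\eps e^{V}+GB .
\end{equation}
The claim finishes the proof, because it gives
\[
P\le\eps e^{0.7u}+0.39u\le\eps+0.5u+0.05u^2\le H(u).
\]

To prove (\ref{e:goal}), note first that $Y\ge1-u\ge0.48$. Since $w\ge\min(2y,1)$, we have $\Omega\ge0.96$, that is, $T\ge0.8$. If $T\ge10$, then $V\ge1$ by (\ref{e:L0}). The right side of (\ref{e:goal}) then exceeds $0.42$, while the left side is below $0.4$. So assume that $0.8\le T\le10$.

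For each row of Table \ref{t:rows},
\begin{equation}\label{e:line}
V+\lambda B\ge b_0+b_1\Omega .
\end{equation}
For the first row, sum (\ref{e:L4}) over the literals and use $k\ge4$ and $Y+u\ge1$. Summing (\ref{e:L0})--(\ref{e:L3}) in the same way gives four inequalities of the form (\ref{e:line}), with $\lambda=0,0.05,0.15,0.30$. Each other row is a convex combination of two consecutive ones among these, with $b_0$ and $b_1$ rounded down.

Fix a row and put $J=G/\lambda$. Since $\eps e^V\ge J(1+V+\log(\eps/J))$, the right side of (\ref{e:goal}) is at least $J(1+b_0+b_1\Omega+\log(\eps/J))$. Write
\[
R=R(T)=2\log\frac{\sinh(T/2)}{T/2},\qquad\mbox{so that}\qquad G=\frac{e^{R-T}}{2.88}.
\]
After division by $J$, we see that (\ref{e:goal}) holds whenever
\[
h(T):=1+b_0+\log(0.45\lambda)+(1+1.2b_1)T-1.1412\lambda T^2-R-2.88\lambda e^{-R}\ge0 .
\]
The function $R$ is nonnegative and convex. Since $2.88\lambda\le1$, the map $x\mapsto x+2.88\lambda e^{-x}$ is convex and nondecreasing on $[0,\infty)$. Therefore $h$ is concave, and it is nonnegative on an interval as soon as it is so at both ends. Table \ref{t:rows} gives these end values. Its intervals cover $[0.8,10]$, which proves (\ref{e:goal}) and Proposition \ref{p:long}. \quad$\Box$

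\begin{table}[h]
\centering
\begin{tabular}{|ccc|cc|cc|}
\hline
$\lambda$ & $b_0$ & $b_1$ & $T_0$ & $T_1$ & $h(T_0)\ge$ & $h(T_1)\ge$\\
\hline
0.32 & 1.326 & $-0.0035$ & 0.80 & 1.83 & 0.023 & 0.013\\
0.30 & 0.332 & 0.423 & 1.83 & 2.20 & 0.011 & 0.014\\
0.24 & 0.199 & 0.386 & 2.20 & 2.45 & 0.009 & 0.007\\
0.20 & 0.110 & 0.362 & 2.45 & 2.75 & 0.011 & 0.008\\
0.15 & 0 & 0.332 & 2.75 & 3.40 & 0.022 & 0.017\\
0.10 & 0 & 0.254 & 3.40 & 4.00 & 0.012 & 0.014\\
0.07 & 0 & 0.208 & 4.00 & 4.70 & 0.010 & 0.022\\
0.05 & 0 & 0.177 & 4.70 & 5.80 & 0.027 & 0.025\\
0.03 & 0 & 0.139 & 5.80 & 7.50 & 0.023 & 0.048\\
0.015 & 0 & 0.111 & 7.50 & 10.0 & 0.067 & 0.226\\
\hline
\end{tabular}
\caption{\label{t:rows}\textit{The inequalities (\ref{e:line}), the interval $[T_0,T_1]$ on which each is used, and lower bounds for $h$ at its ends.}}
\end{table}

\begin{Remark}
The proof uses only (\ref{e:frechet}), (\ref{e:tri2}), and (\ref{e:z}) within each clause. In the basic semidefinite relaxation (see \cite{BHPZ}), each clause carries a distribution on local assignments with moments $y_i$ and $y_{ij}$. Such a distribution obeys (\ref{e:frechet}) and (\ref{e:tri2}), and it satisfies the clause with probability at most $z(C)$. Hence the integrality ratio of that relaxation is at least $27/32$. By \cite{BHPZ}, it is less than $0.8734$.
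\end{Remark}

\section{Conclusions and comments}\label{s:concl}

A single rounding rule, driven by the signs of one Gaussian vector, approximates MAX SAT within any ratio below $27/32$. This improves both the best proved ratio, $5/6$, and the best conjectured ratio, $0.8434$.

The exact approximation threshold remains unknown. Our rule is tight on unit clauses and nearly tight on clauses of lengths two and three, so a substantial gain will probably require a different rule. One candidate thresholds each latent variable at a level depending on its bias. The signs are then no longer symmetric, and a replacement for (\ref{e:cosh}) would be needed.

\appendix
\numberwithin{equation}{section}

\section{More on the rounding probabilities}\label{a:prob}

With $v=\sqrt{y/q}$, one has $q=1/(1+v^2)$, $s=vq$, and $y=v^2q$. Consequently,
\begin{equation}\label{e:pv}
p^\pm=\frac{a\pm\kappa v}{1+v^2}\quad(y\le0.2),\qquad
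p^\pm=\frac{\frac{19}{24}\pm\kappa v+\frac5{24}v^2}{1+v^2}\quad(0.2\le y\le0.8).
\end{equation}

\noindent{\bf Proof of Lemma \ref{l:basic}:}
The bound $m\ge aq$ holds at the ends of the pieces and hence everywhere. Replacing $y$ by $1-y$ gives $m\le1-ay$. On the first piece, $m\le ae^{-y}$ is clear. For $y\ge0.2$ we have $m\le\frac{19}{24}-\frac7{12}y$, while the tangent to $ae^{-y}$ of slope $-\frac7{12}$ has intercept $\frac7{12}(1+\log\frac{12a}7)>0.798>\frac{19}{24}$.

Next, $y\le(1+25v^2)/36$, since this is equivalent to $(5v^2-1)^2\ge0$. By (\ref{e:pv}), the quantity $(1-p^+-0.3s^2)/q$ is therefore at least
\[
\tfrac{71}{480}-\kappa v+\tfrac{19}{24}v^2\qquad\mbox{and}\qquad\tfrac15-\kappa v+\tfrac7{12}v^2
\]
on the first and second pieces, respectively. Both discriminants are nonpositive. On the last piece, $p^+\le0.325+0.4\kappa<0.6$. Finally, $p^-(y)=1-p^+(1-y)\ge0$. \quad$\Box$

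\medskip
\noindent{\bf Proof of Lemma \ref{l:easy}:}
By the arithmetic-geometric mean inequality, $P\le\EE[p_1p_2p_3p_4]\le\max_j\EE[p_j^4]$. We drop the subscript $j$. If $y\le0.2$, then (\ref{e:pv}) and $6\kappa^2\le4a^2$ give
\[
\EE[p^4]=q^4(a^4+6a^2\kappa^2v^2+\kappa^4v^4)\le a^4q^4(1+v^2)^4=a^4 .
\]
If $y\ge0.2$, then $p^+\le0.952$ and $p^-\le0.402$, so $\EE[p^4]<0.43<a^4$.

Now let $y_1\ge0.88$, so that $m_1\le0.2575$ and $\kappa^2q_1\le0.056$. As before, $P\le\max_{j\ne1}\EE[p_1p_j^3]$. By (\ref{e:r1}) and (\ref{e:frechet}), $\sigma_1\sigma_jr(\rho_{1j})\le\kappa^2q_1y_j$. Dropping the subscript $j$ again,
\begin{equation}\label{e:big}
\EE[p_1p^3]\le0.2575(m^3+3m\sigma^2)+0.056\,y(3m^2+\sigma^2).
\end{equation}
If $y\le0.2$, then $m^3+3m\sigma^2\le q^2(0.601+0.581y)\le0.601q$ and $3m^2+\sigma^2\le2.136q$. The right side of (\ref{e:big}) is at most $q(0.155+0.12y)\le0.155$.

If $y\ge0.2$, use $m\sigma^2\le\kappa^2ym^2/a$, $y\sigma^2\le\frac4{27}\kappa^2$, and $y\le\frac{19}{14}-\frac{12}7m$. The right side of (\ref{e:big}) is at most $m^2(0.81-0.76m)+0.004$. This increases with $m$ on the relevant range $m\le0.675$, so it is below $0.14$. \quad$\Box$

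\section{The inequality for pairs}\label{a:pair}

\noindent{\bf Proof of Lemma \ref{l:pair}:}
Call the literals $1$ and $2$, with $y_1\le y_2$. The two branches of $X$ meet at $v_*=44/75>1/\sqrt3$. Put $W=y/w$. Then $W=s$ for $v\le1$. For $v\ge1$,
\begin{equation}\label{e:W}
W=\frac{4v^2}{1+7v^2},\qquad W\le\frac47,\qquad\frac Wv\le\frac12,\qquad\frac{dW}{dv}\le\frac18 .
\end{equation}
Two further facts are needed:
\begin{equation}\label{e:diag}
Xv\le(1+v^2)^2,\qquad q_1q_2(v_1+v_2)\le\frac{3\sqrt3}{8}<\frac23 .
\end{equation}
For the first, the convex function $(1+v^2)^2/v$ has minimum $16/(3\sqrt3)>3$, and its tangent at $1/\sqrt2$ is $3/\sqrt2+1.5v$. For the second, write $v_i=\tan\theta_i$. The left side becomes $\cos\theta_1\cos\theta_2\sin(\theta_1+\theta_2)$, the product of the sines of the angles of a triangle.

Both sides of the inequality in the lemma are affine in $y_{12}$. It is thus enough to check the ends of the range (\ref{e:frechet}), which gives three cases.

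\smallskip\noindent{\it Case 1: $y_{12}=y_1$.}
Here $\rho_{12}=v_1/v_2$ and $y_2-y_1=q_1q_2(v_2^2-v_1^2)$. It suffices to show that
\[
X_1q_1W_2(1+v_1/v_2)\le2 .
\]
If $v_2\ge1$, (\ref{e:W}) reduces this to $X_1(4/7+v_1/2)\le2(1+v_1^2)$. For either branch of $X_1$, that is a quadratic inequality with negative discriminant.

If $v_2\le1$, the left side is $X_1q_1q_2(v_1+v_2)$. For $X_1=3$, apply the second part of (\ref{e:diag}). Otherwise $v_1>1/\sqrt3$, so the expression decreases in $v_2\ge v_1$, and the first part of (\ref{e:diag}) applies at $v_2=v_1$.

\smallskip\noindent{\it Case 2: $y_{12}=0$ and $v_1v_2\le1$.}
Here $\rho_{12}=-v_1v_2$ and $v_1\le1$. The claim is
\begin{equation}\label{e:case2}
X_2s_1+X_1W_2\le2+2v_1v_2 .
\end{equation}
If $v_2\le v_*$, this follows from (\ref{e:diag}) and the identity $s_1+s_2=q_1q_2(v_1+v_2)(1+v_1v_2)$.

Suppose that $v_1\le v_*<v_2$, and put $K=2-3W_2\ge2/7$. Then (\ref{e:case2}) says that $X_2\le(K+2v_1v_2)(1+v_1^2)/v_1$. Using $v_1^2\ge v_1-1/4$, the right side is at least
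\[
\frac K{v_1}+(K+2v_2)v_1+1.5v_2\ge2\sqrt{K(K+2v_2)}+1.5v_2 .
\]
So it is enough that $K(K+2v)\ge1.06^2=1.1236$, where $v=v_2$. For $v_*\le v\le1$, we have $K=\frac12+\frac32(1-v)^2/(1+v^2)$ and $(1+2v)/(1+v^2)\ge\frac32$. Hence
\[
K(K+2v)\ge\tfrac54-(1-v)+\tfrac94(1-v)^2\ge\tfrac54-\tfrac19>1.13 .
\]
For $v\ge1$, we have $K\ge\frac27+\frac{3}{14v^2}$, so $2vK\ge(4v+3/v)/7\ge1$. If $v\le1.4$, then $K^2\ge1/(4v^2)>0.127$, which suffices. If $v\ge1.4$, then $2vK>1.1$ and $K^2>0.08$, which also suffices.

Suppose finally that $v_1>v_*$. For $v_2\le1$, put $x=v_1v_2$ and $D=v_1+v_2$. The left side of (\ref{e:case2}) is
\[
2.12(s_1+s_2)+1.5x(q_1+q_2)=\frac{2.12(1+x)D}{(1-x)^2+D^2}+1.5x\Big(1+\frac{1-x^2}{(1-x)^2+D^2}\Big).
\]
For fixed $x$, this decreases in $D$ on the range $D\ge2\sqrt x>1$. So we may take $v_1=v_2$, where (\ref{e:case2}) is the first part of (\ref{e:diag}). For $v_2>1$, the derivative of the left side of (\ref{e:case2}) in $v_2$ is at most $0.75+X_1/8\le2v_1$. The inequality therefore persists beyond $v_2=1$.

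\smallskip\noindent{\it Case 3: $y_{12}=y_1+y_2-1$ and $v_1v_2\ge1$.}
Here $\rho_{12}=-1/(v_1v_2)$ and $v_2\ge1$. With $\zeta=w/v$, the claim is
\begin{equation}\label{e:case3}
X_1w_1q_1+X_2w_2q_2\le2(w_1w_2+\zeta_1\zeta_2).
\end{equation}
Suppose that $v_1\le1$. At $v_1=1/v_2$, (\ref{e:case3}) is an instance of Case 2. As $v_1$ increases, the right side grows at rate $2w_2=0.5+3y_2\ge2$, and the left side at rate $d(X_1s_1)/dv_1$. For $v_1<v_*$, the latter is $3q_1(1-2y_1)\le3(2y_2-1)\le2w_2$. For $v_1>v_*$, it is at most $2.12\cdot0.37+1.5\cdot0.65<2$, since $ds/dv\le0.37$ and $dy/dv\le0.65$ there.

Suppose that $v_1\ge1$. For $y=\frac12+x$ with $x\ge0$,
\[
Xwq=w(2.12q+1.5s)\le(1+1.5x)(1.81-2.12x)<2 .
\]
Also $w+\zeta\ge2$. For $x\le1/3$, this follows from $1/v\ge2q$, which gives $w+\zeta\ge2+x-3x^2$. For $1/3\le x\le0.38$, it follows from $w\ge3/2$ and $v\le3$. Since $w_i\ge\zeta_i$, the right side of (\ref{e:case3}) is at least $(w_1+\zeta_1)(w_2+\zeta_2)\ge4$. \quad$\Box$

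\section{The inequalities for one literal}\label{a:single}

\noindent{\bf Proof of Lemma \ref{l:single}:}
Regard all quantities as functions of $w\in[0,1.57]$. Table \ref{t:nodes} divides this range into fourteen cells. Let $\underline\varphi$, $\underline\beta$, $\overline y$, and $\overline X$ be the piecewise linear interpolants of its columns. We show that
\begin{equation}\label{e:env}
\varphi\ge\underline\varphi,\qquad\beta\ge\underline\beta,\qquad y\le\overline y,\qquad X\le\overline X .
\end{equation}
Every inequality in the lemma is linear in $(w,\varphi,\beta,y,X)$ and holds for each row of the table, so (\ref{e:env}) proves the lemma. We use the fact that a function with second derivative at most $L\ge0$ on a cell of width $\Delta$ lies at most $L\Delta^2/8$ below its chord.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|cccc|}
\hline
$w$ & $\varphi$ & $\underline\varphi$ & $\underline\beta$ & $\overline y$ & $\overline X$\\
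\hline
0 & 0.1698 & 0.1650 & 0 & 0.001 & 3\\
0.1 & 0.0976 & 0.0936 & 0.220 & 0.011 & 3\\
0.2 & 0.0524 & 0.0484 & 0.424 & 0.040 & 3\\
0.3 & 0.0343 & 0.0303 & 0.600 & 0.084 & 3\\
0.4 & 0.0377 & 0.0337 & 0.742 & 0.139 & 3\\
0.5 & 0.0531 & 0.0491 & 0.848 & 0.201 & 3\\
0.6 & 0.0633 & 0.0618 & 0.917 & 0.266 & 3.02\\
0.7 & 0.0825 & 0.0810 & 1.015 & 0.330 & 3.17\\
0.8 & 0.1084 & 0.1069 & 1.081 & 0.391 & 3.32\\
0.9 & 0.1389 & 0.1374 & 1.125 & 0.449 & 3.47\\
1 & 0.1724 & 0.1690 & 1.150 & 0.501 & 3.62\\
1.15 & 0.2531 & 0.2470 & 1.090 & 0.600 & 3.96\\
1.3 & 0.3618 & 0.3520 & 0.939 & 0.700 & 4.42\\
1.45 & 0.5137 & 0.4950 & 0.677 & 0.800 & 5.12\\
1.57 & 0.7212 & 0.6800 & 0.362 & 0.880 & 6.19\\
\hline
\end{tabular}
\caption{\label{t:nodes}\textit{The envelopes in (\ref{e:env}). The second column gives $\varphi$ itself, rounded down.}}
\end{table}

\smallskip\noindent{\it The bounds on $X$, $y$, and $\beta$.}
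The function $X$ is convex on each cell. The function $y$ has second derivative at least $-1/2$ on $[0,1]$, so it exceeds its chords there by at most $0.000625$. It is linear for $w\ge1$.

On $[0,0.6]$, $\beta$ is at least the concave function $2.25s-0.2075w^2$, whose values are the ones tabulated. On $[0.6,1]$, $\beta=0.75(2.12s+1.5y)-0.2075w^2$ is concave. For $w\ge1$, $\beta=0.75w(2.12q+1.5s)-0.2075w^2$ is also concave, because the factor in parentheses is decreasing and concave. In each case the bound follows from the values at the nodes.

\smallskip\noindent{\it The bound on $\varphi$ for $w\le1$.}
Let $\varphi^+$ and $\varphi^-$ be the two terms in the minimum in (\ref{e:phibeta}). By (\ref{e:pv}), $p^\pm=N/(1+w^2)$ for a polynomial $N$, and
\[
(\varphi^\pm)''=\frac{2(1-w^2)}{(1+w^2)^2}+\frac{(N')^2-NN''}{N^2}.
\]
On $[0,0.5]$, the first term is decreasing, and the second is at most the increasing function $\kappa^2/(a-\kappa w)^2$. Evaluating them at opposite ends of each cell gives $(\varphi^\pm)''\le3.2$. It thus suffices to lower the node values by $0.004$.

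On $[0.5,1]$, the first term is at most $0.96$. Here $N''=5/12$ and $(N')^2=2NN''-139/720$. The second term is $\frac5{12}N^{-1}-\frac{139}{720}N^{-2}\le0.225$. Thus $(\varphi^\pm)''\le1.2$, and it suffices to lower the node values by $0.0015$.

\smallskip\noindent{\it The bound on $\varphi$ for $w\ge1$.}
The four cells have ends $y=0.5,0.6,0.7,0.8,0.88$, and $y$ is affine in $w$. On each cell,
\[
\frac{d^2\varphi^+}{dy^2}=\Big(\frac{1}{p^+}\frac{dp^+}{dy}\Big)^2+\frac{\kappa}{4s^3p^+}
\]
is increasing. Its values at the right ends are below $2.74$, $4.16$, $7.82$, and $22.2$. The corresponding allowances are $0.00343$, $0.0052$, $0.0098$, and $0.018$. At both ends of each cell, $\varphi^+-\underline\varphi$ is at least the allowance (at $w=1$, $\varphi^+=0.17249\ldots$). Hence $\varphi^+\ge\underline\varphi$.

It remains to show that $p^-\le\exp(-\underline\varphi-\frac53w)$. Both sides are convex on each cell. It is therefore enough to find a tangent to the right side that exceeds $p^-$ at both ends of the cell. At the five nodes, $p^-$ is at most
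\[
0.15844,\quad0.10701,\quad0.07029,\quad0.05175,\quad0.03552 .
\]
Take the tangent at the left end of the first cell, and at the midpoints of the other three. The end values of these tangents are at least
\[
(0.1595,\,0.1071),\quad(0.1132,\,0.0791),\quad(0.0791,\,0.0531),\quad(0.0534,\,0.0362).
\]
This establishes (\ref{e:env}). \quad$\Box$

\end{document}
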